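\documentclass[11pt,oneside,letterpaper,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[text={5.8in,8.4in},centering]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf s}
\newcommand{\bj}{\mathbf j}
\newcommand{\bc}{\mathbf c}
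\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dv}{div}

\title[Generic diffusion with phase shift]{Generic global diffusion in optimal time for analytic coupled a priori unstable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider analytic a priori unstable Hamiltonians
\[
H_0(p,q,I)+\eps h(p,q,I,\varphi,t)
\]
with any number of rotors and of hyperbolic degrees of freedom. After a generic analytic potential is added to $h$, there is for every small $\eps$ an orbit whose action follows a prescribed path in time $O(\eps^{-1}\log\eps^{-1})$. The rotors may be coupled to the hyperbolic variables, so that the scattering map has a phase shift. This solves a problem left open by Delshams and Zhang. If there is one rotor, or no phase shift, we need no twist, only one Diophantine frequency. Otherwise we also impose a condition on the resonances, which holds for convex systems. The proof transports volume along the scattering maps.
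\end{abstract}

\maketitle

\section{Introduction}

By KAM theory, a nondegenerate integrable Hamiltonian system remains stable for most initial conditions after a perturbation of size $\eps$. Arnold \cite{Arn64} showed by an example that other orbits can change their action by an amount independent of $\eps$. His mechanism is most transparent for \emph{a priori unstable} systems
\begin{equation}\label{eq:H}
H_\eps=H_0(p,q,I)+\eps f(p,q,I,\varphi,t),
\end{equation}
where $H_0(\cdot,I)$ already has a hyperbolic equilibrium with a homoclinic orbit. For such systems diffusion is expected to be generic, to follow any path in action space, and to have speed of order $\eps/|\log\eps|$; see \cite[Conjecture 2]{DT18}.

For smooth perturbations, generic diffusion has been obtained by variational methods \cite{CY04,Ber08} and by geometric ones \cite{DLS06,DLS16,GLS20}. Analytic perturbations are harder to handle because they cannot be localized. Gelfreich and Turaev \cite{GT17} treated the analytic a priori chaotic case. The analytic a priori stable case is open, and we do not address it.

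Three earlier results are closest to ours.
\begin{itemize}
\item Treschev \cite{Tre04,Tre12} and Davletshin--Treschev \cite{DT18} obtain path following at the expected speed. They assume that $(p,q)$ is two-dimensional, that $H_0$ has the separated form $F(I,P(p,q))$, and that the frequency map is a local diffeomorphism. Their generic perturbations, which may be analytic, depend on all the variables.
\item Chen and de la Llave \cite{CL22} allow several pendulums and rotors, need no twist, and perturb only by a generic analytic potential. They obtain a drift whose size depends on the perturbation, with no time estimate.
\item Delshams and Zhang \cite{DZ24} obtain a drift of arbitrary size under a generic analytic potential, for $H_0=\frac12p^2+V(q)+G(I)$ with one rotor and $G$ strictly convex. They give no time estimate.
\end{itemize}
In all three settings a homoclinic excursion of $H_0$ does not displace the angle $\varphi$: the \emph{phase shift} is zero. Delshams and Zhang point out that their proof needs this, and they leave open the case of a nonzero phase shift, which arises for instance from a coupling term $I\sum_i\lambda_ip_i$.

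Our main result allows a phase shift. It gives path following in time $O(\eps^{-1}\log\eps^{-1})$, in any dimension, under a generic analytic potential. With one rotor the coupling is arbitrary and the frequency only has to be non-constant. With several rotors and zero phase shift, we replace the twist condition by the existence of one Diophantine frequency. With several rotors and a phase shift we need a further condition on the resonances, which convexity implies.

We use the scattering maps of \cite{DLS06,DLS08}, but we build no transition chain. The argument has three parts.
\begin{itemize}
\item We look for a \emph{current}: a distribution of mass over the inner and scattering maps that is almost conserved and carries a flux of order $\eps$ from a source to a sink. A current yields true orbits with $O(1/\eps)$ excursions, each lasting $O(\log\eps^{-1})$.
\item If there is no current, the Hahn--Banach theorem produces a non-constant function of $I$ that cannot decrease along the averaged scattering maps. We show that this function is constant near every non-resonant action, including the Liouville ones.
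\item With a phase shift, scattering maps may be missing over part of a resonant torus. An explicit current, matched to the slow dynamics inside the resonance, shows that the function has no jump there.
\end{itemize}
Preservation of area or volume has been used to force drift in \cite{Moe02,GT17,GLS20}, and to bound travel times in a control problem in \cite{BIN17}. The cross form in the appendix is Shilnikov's device, used for diffusion in \cite{GT17}. The way we vary the potential in Section~\ref{sec:generic} follows \cite{DZ24}. Apart from classical analysis, we quote only the standard theory of normally hyperbolic manifolds, recalled in Section~\ref{sec:scattering}.

\section{Formulation of the main result}

Let $\T=\R/\Z$, and let $\cI\subset\R^n$ be open and convex. In \eqref{eq:H} we take
\[
z=(p,q)\in\R^d\times\T^d,\qquad I\in\cI,\qquad \phi=(\varphi,t)\in\T^n\times\T,
\]
with $n,d\ge1$ and $H_0$ real analytic. We assume the following.
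\begin{enumerate}
\item[(H1)] $H_0(\cdot,I)$ has a hyperbolic equilibrium $z_*(I)=(p_*,q_*)$ and a homoclinic orbit $z_0(t,I)=(p_0,q_0)$. Both are analytic in $I$, and $z_0\to z_*$ locally uniformly in $I$. Along $z_0$, the tangent spaces of the stable and unstable manifolds meet only in the direction of the flow.
\item[(H2)] For each $I$, the curve $t\mapsto q_0(t,I)$ takes some value other than $q_*(I)$ exactly once.
\end{enumerate}
Put $G(I)=H_0(z_*(I),I)$, $\omega=\nabla G$ and $\xi=(\omega,1)$. Let
\[
\beta(t,I)=\int_{-\infty}^t\bigl[\partial_IH_0(z_0(t',I),I)-\omega(I)\bigr]dt',\qquad \gamma(I)=\beta(+\infty,I).
\]
The vector $\gamma$ is the phase shift. We identify $c\in\R^n$ with $(c,0)\in\R^{n+1}$. A \emph{resonance} is a set $Z_{\bar k}=\{I:\bar k\cdot\xi(I)=0\}$, where $\bar k=(k,l)\in\Z^n\times\Z$ is primitive and taken up to sign.
\begin{enumerate}
\item[(H3)] For at least one $I_*\in\cI$ the frequency is Diophantine: there are $c_*,\tau_*>0$ with $|\bar k\cdot\xi(I_*)|\ge c_*|\bar k|^{-\tau_*}$ for all nonzero integer vectors $\bar k$.
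\item[(H4)] One of the following holds.
\begin{enumerate}
\item[(a)] $\gamma\equiv0$.
\item[(b)] If a connected analytic hypersurface $N$ is contained in a resonance $Z_{\bar k}$, then it is contained in no other resonance, and $k$ is not everywhere tangent to $N$.
\end{enumerate}
\end{enumerate}

\begin{definition}
For $\sigma>0$, let $\cP_\sigma$ be the Banach space of real analytic potentials $g(q,\varphi,t)$ with a bounded holomorphic extension to $\{|\mathrm{Im}(q,\varphi,t)|<\sigma\}$. Let $\mathcal U$ be any open set containing all the points $(z_*(I),I,\phi)$ and $(z_0(t,I),I,\phi)$.
\end{definition}

\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H4)}, and let $h$ be real analytic on $\mathcal U$. For every continuous path $\Gamma:[0,1]\to\cI$ and every $\delta>0$ there is an open and dense set $\mathcal G\subset\cP_\sigma$ with the following property.

For each $g\in\mathcal G$ there are $\eps_0,C>0$ such that, for all $\eps\in(0,\eps_0)$, the Hamiltonian $H_0+\eps(h+g)$ has an orbit on a time interval $[0,t_*]$ with
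\[
t_*\le \frac C\eps\log\frac1\eps,\qquad |I(t)-\Gamma(\varsigma(t))|<\delta\quad(0\le t\le t_*),
\]
where $\varsigma:[0,t_*]\to[0,1]$ is an increasing homeomorphism. The sets $\mathcal G$ contain a common residual set, independent of $\Gamma$ and $\delta$.
\end{theorem}

\begin{remark}
If $n=1$, then (H4b) is automatic, and (H3) holds whenever $\omega$ is not constant. Both also hold, for any $n$, if $D^2G$ is definite. Indeed $\omega$ is then an open map, and $Z_{\bar k}$ has normal $D^2G\,k$, which is not orthogonal to $k$. Distinct resonances through a point have independent vectors $k$, hence independent normals.
\end{remark}

\begin{remark}
The transversality in (H1) is automatic for $d=1$. For $d>1$ it is the condition behind the one-variable Melnikov theory used in \cite{DZ24}. For a product of pendulums, with or without the coupling $I\sum\lambda_ip_i$, we get (H1) and (H2) by moving one pendulum along its separatrix and leaving the others at rest.

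Condition (H2) holds for every orbit of $\frac12p^2+V(q)$ homoclinic to a global maximum of $V$. Such an orbit has $\dot q_0\ne0$. If (H2) failed, the self-intersections of $q_0$ would accumulate at a tangency, where the two velocities are equal or opposite. The first case makes the orbit periodic, and the second forces $\dot q_0=0$ halfway between the two times. Thus Theorem~\ref{thm:main} contains the theorem of \cite{DZ24}.
\end{remark}

\begin{remark}
The order of $t_*$ cannot be improved. For an uncoupled pendulum and rotors with $G=\frac12|I|^2$, and any analytic perturbation, a drift of order one takes time at least $c\,\eps^{-1}\log\eps^{-1}$ \cite{BBB03}.

Nor can (H3) be dropped. Let $n=1$, $H_0=\frac12p^2+\cos2\pi q$, $h=I\sin2\pi\varphi$ and $|\partial_\varphi g|\le1$. With $w=\cos2\pi\varphi$ we have $\dot w=-2\pi\eps(1-w^2)$ and $\dot I=-\eps(2\pi Iw+\partial_\varphi g)$. In the region $I\ge1$, the action decreases while $w\ge\frac12$. It then changes by a factor less than $e$ while $|w|\le\frac12$, and it increases ever after. So no orbit follows the path $2\to10\to2$ with $\delta=1$.
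\end{remark}

\begin{remark}
We do not know whether (H4) can be removed. It matters only when $n\ge2$ and $\gamma\not\equiv0$. Also, in their setting Davletshin and Treschev \cite{DT18} obtain an accuracy $\delta$ that is a power of $\eps$, and an open dense set independent of the path. We do not prove these refinements.
\end{remark}

\section{Geometric description of the diffusion}

\subsection{Scattering maps and currents}\label{sec:scattering}

Let $f=h+g$. All estimates below are locally uniform in $g$. We work over a compact convex set $\cK\subset\cI$ and modify the system outside a neighborhood of it. We replace $H_0(z,I)$ by $H_0(z,\iota(I))$, where $\iota:\R^n\to\cI$ is smooth, equal to the identity near $\cK$ and constant far away, and we cut off $f$ to the region where $\iota=\id$. We may then let $x=(I,\varphi)$ range over a compact torus $X$. Our orbits will stay over $\cK$.

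We use the following standard facts \cite{Fen77,HPS77,DLS08}. For small $\eps$, the time-one map $F$ has a normally hyperbolic invariant manifold $\Lambda_\eps$, a graph over $X$ close to $\Lambda_0=\{z=z_*(I)\}$. The tangential growth for $\eps=0$ is polynomial. Hence $\Lambda_\eps$, its stable and unstable manifolds and their strong foliations have any prescribed finite smoothness, jointly with $\eps$. Straightening them gives coordinates $(x,\su,\sv)\in X\times\R^d\times\R^d$ near $\Lambda_\eps$ in which
\begin{equation}\label{eq:fenichel}
F(x,\su,\sv)=\bigl(T(x)+E,\ A^u\su,\ A^s\sv\bigr),\qquad \|(A^u)^{-1}\|,\ \|A^s\|\le\mu_0<1.
\end{equation}
Here $E,A^u,A^s$ depend on $(x,\su,\sv)$, and $E=0$ when $\su=0$ or $\sv=0$. On each of $\{\su=0\}$ and $\{\sv=0\}$, the symplectic form is the pullback by $x$ of its restriction to $\Lambda_\eps$. So the \emph{inner map} $T$ and all scattering maps preserve the symplectic volume $\nu=(1+O(\eps))\,dI\,d\varphi$ of $\Lambda_\eps$.

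Put $K(I,\phi)=f(z_*(I),I,\phi)$ and $K_1(I,\varphi)=\int_0^1K(I,\varphi+t\omega,t)\,dt$. Then
\begin{equation}\label{eq:inner}
T=T_0+O(\eps),\qquad T_0(I,\varphi)=(I,\varphi+\omega),\qquad I\circ T=I-\eps\,\partial_\varphi K_1+O(\eps^2).
\end{equation}
Write $f_0(t)=f(z_0(t),I,\phi+t\xi+\beta(t))$ and $D=\xi\cdot\partial_\phi$. The Melnikov potential and the Melnikov function are
\begin{align*}
\cL(I,\phi)&=-\int_{-\infty}^0\bigl[f_0(t)-K(I,\phi+t\xi)\bigr]dt-\int_0^\infty\bigl[f_0(t)-K(I,\phi+\gamma+t\xi)\bigr]dt,\\
M(I,\phi)&=D\cL(I,\phi)+K(I,\phi+\gamma)-K(I,\phi).
\end{align*}
They are smooth, and analytic in $\phi$. For fixed $I$, a \emph{line} is a set $\phi+\R\xi\subset\T^{n+1}$. A zero of $M$ is \emph{simple} if $DM\ne0$ there, and \emph{triple} if $DM=D^2M=0$ there.

A \emph{channel} is a closed ball $\cD$ in the interior of $\cK\times\T^n$, together with a continuous function $\tau$ on $\cD$ such that $(\varphi,0)+\tau(x)\xi$ is a simple zero of $M(I,\cdot)$. Channels persist under small changes of $g$. We use only balls with rational center and radius, so there are countably many channels.

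\begin{lemma}\label{lem:scattering}
Fix a channel. For small $\eps$ and for $x$ in a fixed neighborhood of $\cD$, the strong unstable fiber of $x$ meets $W^s(\Lambda_\eps)$ transversally, near the unperturbed orbit $z_0(t-\tau(x))$. The intersection point lies on the strong stable fiber of a point $S(x)$. The scattering map $S$ is smooth in $(x,\eps)$, and
\begin{gather*}
S=S_0+O(\eps),\qquad S_0(I,\varphi)=(I,\varphi+\gamma),\qquad I\circ S=I+\eps\,\bj+O(\eps^2),\\
\bj(x)=\partial_\varphi\cL(I,\varphi,0)+\int_0^{\tau(x)}\partial_\varphi M(I,\varphi+t\omega,t)\,dt .
\end{gather*}
For fixed large $\ell$, let $\Pi(x,\su)$ be the $\su$-coordinate of $F^{2\ell}(T^{-\ell}x,\su,0)$. Then $\|(\partial_\su\Pi)^{-1}\|=O(1/\eps)$ at the intersection.
\end{lemma}

\begin{proof}
For $\eps=0$, $\Pi(x,\cdot)$ vanishes on a curve, parametrized by the time shift $\tau$ of the homoclinic orbit. By (H1), $\partial_\su\Pi$ has rank $d-1$ on this curve. Choose a vector $e$ transverse to its range. Solving $d-1$ of the equations $\Pi=0$, we obtain a nearby curve on which $\Pi=\varpi(x,\tau,\eps)\,e$, with $\varpi$ smooth and $O(\eps)$.

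The function $P=H_0-G$ vanishes on $W^u(\Lambda_0)$ and on $W^s(\Lambda_0)$. So $dP$ annihilates the range of $\partial_\su\Pi$, and $dP(e)\ne0$. Also $dP=0$ on $\Lambda_0$, so $P=O(\eps^2)$ on $\Lambda_\eps$. We have $\dot P=\eps\{P,f\}$, and $\{P,f\}=Df-\frac d{dt}f$ along unperturbed orbits. Integrate $\dot P$ backward from the image point, and forward from its projection to $\{\su=0\}$. This gives
\[
dP(e)\,\varpi=\eps\int_{-\infty}^\infty\Bigl(Df-\frac d{dt}f\Bigr)dt+O(\eps^2)=-\eps M\bigl(I,(\varphi,0)+\tau\xi\bigr)+O(\eps^2).
\]
For the last equality, subtract the corresponding integrand for $K$, which is zero, on each half-line. The implicit function theorem for $\varpi/\eps$ now gives the intersection, the smoothness, and the bound on $(\partial_\su\Pi)^{-1}$.

Finally, integrate $\dot I=-\eps\,\partial_\varphi f$ along the homoclinic orbit and its two asymptotic orbits. To first order, the actions of the latter differ at time $\tau$ by $\eps\,\partial_\varphi\cL(I,(\varphi,0)+\tau\xi)$. Going back to time $0$ adds $\eps\int_0^\tau\partial_\varphi[K(\cdot+\gamma)-K]\,dt$. The sum is $\eps\,\bj$.
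\end{proof}

\begin{definition}
Fix finitely many channels, with balls $\cD_a$ and scattering maps $S_a$. A \emph{current} is a family $\bc=(\psi,(\chi_a))$ of functions on $X$, where $\chi_a\ge0$ is supported in $\cD_a$ and $\psi$ has any sign. Its divergence is
\[
\dv\bc=\psi-\psi\circ T^{-1}+\sum_a\bigl(\chi_a-\chi_a\circ S_a^{-1}\bigr).
\]
Let $B\subset\cK$ be a ball. We call $\bc$ a \emph{$C$-current over $B$} if its components are supported in $\overline B\times\T^n$, bounded by $C$, and $\eps^{-1}$-Lipschitz.
\end{definition}

The next statement is our shadowing tool. It is proved in Appendix~\ref{sec:shadowing}. We write $\|\cdot\|_1$ for the norm of $L^1(\nu)$.

\begin{proposition}\label{prop:shadowing}
Let $B_1,\dots,B_L$ be open balls, $L\ge2$, with $\overline{2B_i}$ in the interior of $\cK$. Let $\alpha_0(I),\dots,\alpha_L(I)$ be smooth probability densities, with $\alpha_{i-1}$ and $\alpha_i$ supported in $B_i$. Fix finitely many channels and a constant $C$. Then there is $C'$ such that the following holds for small $\eps$. Suppose that for each $i$ there is a $C$-current $\bc_i$ over $B_i$ with
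\[
\|\dv\bc_i-\eps(\alpha_{i-1}-\alpha_i)\|_1\le\frac\eps{5L}.
\]
Then there are an orbit of $H_\eps$ and times $0=t_0<\dots<t_L\le C'\eps^{-1}\log\eps^{-1}$ such that $I(t)\in3B_i$ for $t\in[t_{i-1},t_i]$.
\end{proposition}

\subsection{Conditions on the Melnikov function}

By (H3), every resonance is a proper analytic subset of $\cI$. It is therefore a countable union of connected analytic submanifolds of positive codimension, which we call \emph{strata}. Fix a countable set $\cQ\subset\cI$ whose intersection with each stratum is dense in it. For primitive $\bar k$, let $K_{\bar k}(I,\theta)$ be the mean of $K(I,\cdot)$ over the subtorus $\{\bar k\cdot\phi=\theta\}$.

\begin{definition}
Let $\mathcal R$ be the set of $g\in\cP_\sigma$ for which $f=h+g$ has the following properties.
\begin{enumerate}
\item[(G1)] For every $I$, no line contains $n+1$ distinct triple zeros of $M$, and only countably many lines contain $n$ of them.
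\item[(G2)] There are no $I$, $\phi$, $c\in\R^n$ and real numbers $t_i,t_i'$, $1\le i\le3n+3$, such that the points $\phi+ic+t_i\xi$ and $\phi+ic+t_i'\xi$ are $6n+6$ distinct zeros of $M(I,\cdot)$ and the integrals $\int_{t_i}^{t_i'}M(I,\phi+ic+t\xi)\,dt$ are all equal.
\item[(G3)] For every $I\in\cQ$, $\cL(I,\cdot)$ is a Morse function, and each $K_{\bar k}(I,\cdot)$ attains its maximum and its minimum at unique, nondegenerate points.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:generic}
The set $\mathcal R$ is residual in $\cP_\sigma$.
\end{proposition}

\begin{proposition}\label{prop:current}
Let $g\in\mathcal R$ and $\eta>0$. Let $B$ be an open ball with $\overline{2B}$ in the interior of $\cK$, and let $\alpha(I),\alpha'(I)$ be smooth probability densities supported in $B$. Then there are finitely many channels and a constant $C$ such that, for all potentials near $g$ and all small $\eps$, some $C$-current $\bc$ over $B$ satisfies
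\[
\|\dv\bc-\eps(\alpha-\alpha')\|_1\le\eta\eps .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $0=s_0<\dots<s_L=1$, $L\ge2$, and open balls $B_i\supset\Gamma([s_{i-1},s_i])$ of radius at most $\delta/5$, with $\overline{2B_i}\subset\cI$. Choose $\cK$ and the densities $\alpha_i$ as in Proposition~\ref{prop:shadowing}. For $g\in\mathcal R$, apply Proposition~\ref{prop:current} to each $B_i$ with $\eta=1/(5L)$, and then Proposition~\ref{prop:shadowing}. This gives the orbit, with $\varsigma(t_i)=s_i$, for all potentials in an open neighborhood of $g$. Let $\mathcal G$ be the union of these neighborhoods. It is dense by Proposition~\ref{prop:generic}.
\end{proof}

Proposition~\ref{prop:generic} is proved in Section~\ref{sec:generic}. The rest of this section proves Proposition~\ref{prop:current}, and $g\in\mathcal R$ is now fixed.

\subsection{Fluxes}

By (G1) and analyticity, the zeros of $M$ along a line are isolated. A sign change is either a simple or a triple zero.

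\begin{lemma}\label{lem:zeros}
Suppose that $I$ lies on at most one resonance. If $M(I,\cdot)$ has mean zero over the closure of a line, then this line contains a simple zero. On almost every line, all sign changes of $M$ are simple zeros.
\end{lemma}

\begin{proof}
The closure of a line has dimension at least $n$, so lines can be closed only if $n=1$. By minimality, a nonzero function with mean zero on the closure changes sign infinitely often along the line. If the line is not closed, this gives infinitely many distinct points. If it is closed, it gives at least $2=n+1$. By (G1), one of them is a simple zero.

For $n=1$, the last claim is part of (G1). For $n\ge2$, suppose that the segment $\phi+[0,1]\xi$ contained a triple zero for a set of $\phi$ of positive measure. By Poincar\'e recurrence, some line would contain infinitely many triple zeros, contrary to (G1).
\end{proof}

A \emph{flux at $I_0$} is a vector field, defined near $I_0$, of the form
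\[
J(I)=\sum_a\int_{\T^n}p_a(\varphi)\,\bj_a(I,\varphi)\,d\varphi .
\]
The sum runs over finitely many channels. The functions $p_a\ge0$ are smooth, $\{I_0\}\times\operatorname{supp}p_a$ lies in the interior of $\cD_a$, and $\sum p_a=1$. When $\gamma\equiv0$, we drop the condition $\sum p_a=1$.

The next lemma has no arithmetic hypothesis. This matters because $M$ need not be of the form $D\Phi$ when there is a phase shift and $\omega(I_0)$ is Liouville.

\begin{lemma}[Positive flux]\label{lem:flux}
Let $c\in\R^n\setminus\{0\}$. Suppose that $I_0$ lies on no resonance, or that it lies on exactly one resonance $Z_{\bar k}$, with $k\cdot\gamma(I_0)\in\Z$ and $k\cdot c\ne0$. Then some flux at $I_0$ satisfies $c\cdot J(I_0)>0$.
\end{lemma}

\begin{proof}
We omit $I_0$ from the notation. In both cases, the Fourier coefficient $\widehat M_m$ vanishes for every $m\in\Z^{n+1}$ with $m\cdot\xi=0$. By Lemma~\ref{lem:zeros}, every line contains a simple zero.

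\textbf{Step 1: the best flux.} Put
\[
v(\phi)=\sup\Bigl\{\int_0^\tau\partial_cM(\phi+t\xi)\,dt\ :\ \phi+\tau\xi\text{ is a simple zero}\Bigr\}.
\]
This function is lower semicontinuous and bounded below. It is nonnegative at simple zeros, and
\begin{equation}\label{eq:v}
v(\phi+t\xi)=v(\phi)-\int_0^t\partial_cM(\phi+t'\xi)\,dt'.
\end{equation}
In particular $\int_{\T^n}v(\varphi,0)\,d\varphi=\int_{\T^{n+1}}v$.

Suppose that this integral is positive, possibly infinite. By monotone convergence it stays positive when the supremum is restricted to a suitable finite set of channels covering $\{I_0\}\times\T^n$. Approximate the optimal choice of channel in $L^1$ by a smooth partition of unity $(p_a)$. Since $\partial_c\cL(\cdot,0)$ has mean zero, the resulting flux has $c\cdot J>0$. So we assume $\int v\le0$ and seek a contradiction.

\textbf{Step 2: approximate primitives.} Now $v\in L^1$, and $Dv=-\partial_cM$ by \eqref{eq:v}. Let $\mathcal F_j$ be the Fej\'er kernels. Define trigonometric polynomials $\Phi_j=\Phi*\mathcal F_j$, where $\Phi$ is the formal series with mean zero and
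\[
\widehat\Phi_m=\frac{\widehat M_m}{2\pi i\,m\cdot\xi}\quad\text{if }m\cdot\xi\ne0,\qquad
\widehat\Phi_m=-\frac{\widehat v_m}{2\pi i\,m\cdot c}\quad\text{if }m\cdot\xi=0,\ m\ne0 .
\]
Then $D\Phi_j=M*\mathcal F_j\to M$ uniformly, and $\partial_c\Phi_j=\int v-v*\mathcal F_j\le-v*\mathcal F_j$.

Let $\phi'$ be a point where $M$ changes sign along its line. By Lemma~\ref{lem:zeros}, almost every nearby line has a simple zero near $\phi'$. So $v\ge-o(1)$ almost everywhere on shrinking neighborhoods of $\phi'$. As $v$ is bounded below,
\begin{equation}\label{eq:star}
\limsup_j\partial_c\Phi_j(\phi_j')\le0\qquad\text{whenever }\phi_j'\to\phi'.
\end{equation}

\textbf{Step 3: a maximum and a minimum on one line.} Put $\cM(\phi,t)=\int_0^tM(\phi+t'\xi)\,dt'$. It is the limit of $\Phi_j(\phi+t\xi)-\Phi_j(\phi)$, uniformly for bounded $t$. Call $\phi$ a \emph{summit} if $\cM(\phi,t)\le0$ for all $t$. Summits form a compact set. So there is $\eta_0>0$ such that $\min_{0\le t\le1}\cM(\phi,\pm t)<-\eta_0$ for every summit and both signs. Choose $t_1\ge1$ with $t_1\xi$ so close to $0\in\T^{n+1}$ that $|\cM(\phi+t_1\xi,t)-\cM(\phi,t)|<\eta_0$ for all $\phi$ and $|t|\le1$. Put
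\[
\mu(\phi)=\min_{0\le t\le t_1}\cM(\phi,t).
\]
If $\phi$ is a summit, or close to one, this minimum is attained at neither endpoint.

Fix a small $\lambda\in(0,1)$. Let $\phi_j$ maximize $\Phi_j+\lambda\mu$ on $\T^{n+1}$, and pass to a subsequence with $\phi_j\to\phi_*$. Then
\begin{equation}\label{eq:max}
\cM(\phi_*,t)+\lambda\mu(\phi_*+t\xi)\le\lambda\mu(\phi_*)\qquad(t\in\R).
\end{equation}
Thus $\sup_t\cM(\phi_*,t)=O(\lambda)$, and by compactness $\phi_*$ is close to a summit when $\lambda$ is small. Hence, for some $r>0$,
\begin{equation}\label{eq:mu}
\mu(\phi+t\xi)=\mu(\phi)-\cM(\phi,t)\qquad\text{for $\phi$ near $\phi_*$ and }|t|\le r .
\end{equation}
With \eqref{eq:max}, this gives $\cM(\phi_*,t)\le0$ for $|t|\le r$. After reducing $r$, the inequality is strict for $t\ne0$. So for $|s|\le s_0$, with $s_0$ small, the extrema
\[
a(s)=\max_{|t|\le r}\cM(\phi_*+sc,t),\qquad b(s)=\mu(\phi_*+sc)
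\]
are attained only at interior points, and $M$ changes sign there. Note that $a(0)=0$.

\textbf{Step 4: their difference is constant.} Put $e_j(s)=\Phi_j(\phi_j+sc)-\Phi_j(\phi_j)$. The Lipschitz functions
\[
\max_{|t|\le r}\Phi_j(\phi_j+sc+t\xi)-\Phi_j(\phi_j),\qquad \min_{0\le t\le t_1}\Phi_j(\phi_j+sc+t\xi)-\Phi_j(\phi_j)
\]
of $s$ equal $e_j+a+o(1)$ and $e_j+b+o(1)$ respectively. Where their derivatives exist, these are values of $\partial_c\Phi_j$ at extremizers. The extremizers accumulate only at sign changes, so by \eqref{eq:star} the derivatives are at most $o(1)$, uniformly in $s$. Therefore, for $-s_0\le s\le0$,
\[
a_j:=e_j(s)+a(s)\ge-o(1),\qquad b_j:=e_j(s)+b(s)-b(0)\ge-o(1).
\]
Now compare the values of $\Phi_j+\lambda\mu$ at $\phi_j$ and at $\phi_j+sc+t\xi$, where $t$ realizes $a(s)$. By \eqref{eq:mu} we get $(1-\lambda)a_j+\lambda b_j\le o(1)$. So $a_j$ and $b_j$ both tend to zero, and $b(s)-a(s)=b(0)$ on $[-s_0,0]$.

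The number $b(s)-a(s)$ is the integral of $M$ between two zeros on the line through $\phi_*+sc$. They are distinct, because $M$ changes sign at them in opposite directions. Take $s=-is_1$, $1\le i\le3n+3$, with $s_1>0$ small. Zeros with different $i$ are distinct too, because $\{(t,s):t\xi+sc\in\Z^{n+1}\}$ is discrete. This contradicts (G2).
\end{proof}

\subsection{Constructing the currents}

Suppose that Proposition~\ref{prop:current} is false, and enumerate the channels. There are $g_j\to g$ and $\eps=\eps_j\to0$ such that the first $j$ scattering maps are defined, but no $j$-current over $B$ using them satisfies the conclusion. These currents form a convex set. The Hahn--Banach theorem in $L^1(\nu)$ gives functions $u_j$, with $|u_j|\le1$, such that for all these currents
\begin{equation}\label{eq:HB}
\int u_j\,(\alpha-\alpha')\,d\nu\ \ge\ \eta+\frac1\eps\int u_j\dv\bc\,d\nu .
\end{equation}
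Pass to a weak-$*$ limit $u$ of $u_j$. Taking $\bc=0$ gives $\int u(\alpha-\alpha')\ge\eta$. We shall show that $u$ is constant on $B\times\T^n$, which is a contradiction.

Consider a sequence of currents that use a fixed finite set of channels, are supported in a fixed compact subset of $B\times\T^n$, are uniformly bounded, and have Lipschitz constants $O(\eps^{-1/2})$. Any constant positive multiple of them is admissible in \eqref{eq:HB} for large $j$. Replacing $\psi$ by $-\psi\circ T$, we deduce
\begin{equation}\label{eq:test}
\liminf_j\frac1\eps\int u_j\Bigl[\psi\circ T-\psi+\sum_a\bigl(\chi_a\circ S_a^{-1}-\chi_a\bigr)\Bigr]d\nu\ \ge\ 0 .
\end{equation}
When all $\chi_a$ vanish we can change the sign of $\psi$, so the limit is zero.

\begin{lemma}\label{lem:monotone}
On $B\times\T^n$, the function $u$ depends only on $I$. If $J$ is a flux at $I_0\in B$, then $J\cdot\nabla u\ge0$ near $I_0$ in the sense of distributions. If no closed half-space $\{c\cdot J\le0\}$ contains all the flux vectors $J(I_0)$, then $u$ is constant near $I_0$.
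\end{lemma}

\begin{proof}
Taking a fixed smooth $\psi$ in \eqref{eq:test} shows that $u$ is $T_0$-invariant. Almost every $I$ is non-resonant, so $u=u(I)$.

Next take $\psi=0$ and $\chi_a=A(I)p_a(\varphi)$, with $A\ge0$ smooth and supported near $I_0$. The sum $\sum\chi_a$ is $S_0$-invariant. So $\eps^{-1}\sum(\chi_a\circ S_a^{-1}-\chi_a)$ is bounded in $C^1$, and along a subsequence it converges uniformly to a function $f_1$. By \eqref{eq:test}, $\int uf_1\ge0$. Since $S_a$ preserves $\nu$, for smooth $\Psi(I)$ we have
\[
\int\Psi f_1=\lim\frac1\eps\sum_a\int\chi_a\,(\Psi\circ S_a-\Psi)\,d\nu=\int A\,J\cdot\nabla\Psi\,dI .
\]
Thus $\int f_1\,d\varphi=-\nabla\cdot(AJ)$, which proves the second claim.

Under the last hypothesis, $0$ is interior to the convex hull of finitely many flux vectors $J_i(I_0)$. Near $I_0$, every constant vector is then a combination of the $J_i$ with smooth positive coefficients. So all directional derivatives of $u$ are nonnegative, and hence zero.
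\end{proof}

Lemma~\ref{lem:flux} leaves out the resonances on which the phase shift moves the slow angle. There $M$ has nonzero mean on some resonant subtori, and it may have no zeros on them. We treat these resonances by a different argument.

\begin{lemma}[Crossing a resonance]\label{lem:crossing}
Let $N\subset Z_{\bar k}$ be an analytic hypersurface, and let $I_0\in N\cap B$ lie on no other resonance. Assume that:
\begin{enumerate}
\item $k$ is transverse to $N$ at $I_0$, so that nearby actions can be written $I=\hat I+yk$ with $\hat I\in N$;
\item $\Omega:=\bar k\cdot\xi=\kappa(I)\,y^r$ near $I_0$, with $r\ge1$ and $\kappa$ smooth and nonzero;
\item $\gamma_k:=k\cdot\gamma$ is not an integer at $I_0$;
\item $K_{\bar k}(I_0,\cdot)$ attains its maximum and its minimum at unique, nondegenerate points.
\end{enumerate}
If $u$ equals constants $u^\pm$ on the two sides $\pm y>0$ near $I_0$, then $u^+=u^-$.
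\end{lemma}

\begin{proof}
Write $dI=d\hat I\,dy$, $\theta=k\cdot\varphi$ and $\bar K=K_{\bar k}$. By \eqref{eq:inner}, the map $T$ changes $\theta$ by $\Omega+O(\eps)$. It changes $y$ by $-\eps\varrho+O(\eps^2)$, where $\varrho=\nabla y\cdot\partial_\varphi K_1$. At $y=0$, the mean of $\varrho$ over $\{k\cdot\varphi=\theta\}$ is $\partial_\theta\bar K$. The mean of $M$ over $\{\bar k\cdot\phi=\theta\}$ is
\[
\Delta(\hat I,\theta)=\bar K(\hat I,\theta+\gamma_k)-\bar K(\hat I,\theta).
\]

At $I_0$, $\Delta$ is negative at the maximum point of $\bar K$ and positive at the minimum point. So it changes sign at some $\theta_0$. The value $\bar K(\theta_0)=\bar K(\theta_0+\gamma_k)$ is neither the maximum nor the minimum, since it is taken twice. By Lemma~\ref{lem:zeros} and compactness, there are an open interval $\Theta\ni\theta_0$ and smooth functions $p_a\ge0$, supported in channels as in the definition of a flux, with $\sum p_a=1$ on $\{k\cdot\varphi\in\Theta\}$. Shrink $\Theta$, and then $N$, so that for all $\hat I\in N$:
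\begin{itemize}
\item property (4) holds, and $\bar K$ stays away from its extreme values on $\Theta\cup(\Theta+\gamma_k)$;
\item $\Delta>0$ on a fixed subinterval $\Theta_+\Subset\Theta$, and $\Delta<0$ on another one, $\Theta_-$.
\end{itemize}
By analyticity, almost every $\hat I\in N$ lies on no other resonance.

\textbf{Step 1: inside the resonance.} Put $\lambda=\eps^{1/(r+1)}\ge\eps^{1/2}$ and $y=\lambda Y$. Let $U(\hat I,Y,\varphi)$ be a weak-$*$ limit of $u_j$ in these variables. We apply \eqref{eq:test} to fixed smooth compactly supported functions of $(\hat I,Y,\varphi)$. Their supports have volume $O(\lambda)$.

A general $\psi$ shows that $U$ is invariant under $\varphi\mapsto\varphi+\omega(\hat I)$. Hence $U=U(\hat I,Y,\theta)$. For $\psi=\psi(\hat I,Y,\theta)$ we have
\[
\psi\circ T-\psi=\lambda^r\bigl(\kappa Y^r\partial_\theta\psi-\varrho\,\partial_Y\psi\bigr)+O(\eps),
\]
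with $\kappa$ and $\varrho$ evaluated at $y=0$. Since $\lambda\cdot\lambda^r=\eps$, it follows that for almost every $\hat I$ the function $U$ is invariant under the Hamiltonian flow of
\[
\cE(Y,\theta)=\frac\kappa{r+1}Y^{r+1}+\bar K(\theta).
\]
Finally, take $\psi=0$ and $\chi_a=Ap_a$, where $A(\hat I,Y,\theta)\ge0$ is supported in $\{\theta\in\Theta\}$. This gives
\begin{equation}\label{eq:jump}
U(\hat I,Y,\theta+\gamma_k)\ge U(\hat I,Y,\theta)\qquad\text{for almost every point with }\theta\in\Theta .
\end{equation}
This jump changes $\cE$ by $\Delta(\theta)$. The function $\Delta$ is analytic, and its range on $\Theta$ is a neighborhood of $0$.

Fix a typical $\hat I$. If $r$ is even, the level sets of $\cE$ are connected, so $U=U(\cE)$. By \eqref{eq:jump}, $U(\cE+\Delta)\ge U(\cE)$ for almost every $\cE$ and almost every small $\Delta$ of either sign. So $U$ is constant.

If $r$ is odd, we may assume $\kappa>0$, changing the sign of $\cE$ if necessary. Choose $\cE_1<\max\bar K$ larger than all the other critical values of $\bar K$ and than its values on $\Theta\cup(\Theta+\gamma_k)$. Levels between $\cE_1$ and $\max\bar K$ are connected and symmetric in $Y$. Higher levels have one component in each of the regions $\pm Y>0$. Thus $U=U^\pm(\cE)$ on $\{\cE>\cE_1,\ \pm Y>0\}$, and $U^+=U^-$ below $\max\bar K$. As before, \eqref{eq:jump} shows that $U^+$ and $U^-$ are constant, and so they are equal.

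In both cases there are $Y_0>0$ and a function $U_0$ such that
\[
U=U_0(\hat I)\qquad\text{for }|Y|\ge Y_0 .
\]

\textbf{Step 2: matching.} We show that $U_0=u^+$; the side $y<0$ is treated in the same way. Let $b\ge0$ be a smooth nonzero function on $\T$, supported in $\Theta_+$ or in $\Theta_-$. Put
\[
A_0(I,\theta)=\int_\theta^{\theta+\Omega(I)}b,\qquad \psi_0(I,\theta)=\int_{\theta-\gamma_k(I)}^\theta b .
\]
Expressing both through a primitive of $b$, we find the exact identity
\begin{equation}\label{eq:balance}
\psi_0\circ T_0-\psi_0+A_0\circ S_0^{-1}-A_0=0 .
\end{equation}
We assume $\Omega>0$ for $y>0$, so that $A_0\ge0$ there. Otherwise we change the signs of $A_0$ and $\psi_0$.

Let $\zeta_1$ be smooth and nondecreasing, equal to $0$ on $(-\infty,Y_0]$ and to $1$ on $[Y_0+1,\infty)$. For a small fixed $\rho>0$ and a smooth compactly supported $\zeta_0(\hat I)\ge0$, put
\[
\zeta(y)=\zeta_1(y/\lambda)-\zeta_1(y/\rho),\qquad \psi=\zeta_0\zeta\psi_0,\qquad \chi_a=\zeta_0\zeta A_0p_a .
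\]
We have $|y\zeta'|\le C$, $|\zeta''|\le C/\eps$ and $|A_0|\le C|y|$, with constants independent of $\rho$ and $\eps$. In particular $\nabla\chi_a$ is bounded. By \eqref{eq:balance}, the bracket in \eqref{eq:test} would vanish if $T$ and $S_a$ were replaced by $T_0$ and $S_0$. It therefore equals
\[
-\eps\,\zeta_0\,\zeta'(y)\,(\varrho\psi_0)\big|_{y=0}+O(\eps),
\]
and it is supported in $\{0\le y\le C\rho\}$. In the limit, the two terms of $\zeta'$ see $U_0$ and $u^+$ respectively. So \eqref{eq:test} gives
\[
\int_N\zeta_0\,(u^+-U_0)\Bigl(\int_\T\psi_0\,\partial_\theta\bar K\,d\theta\Bigr)d\hat I\ \ge\ -C\rho .
\]
Integration by parts shows that the inner integral equals $\int b\,\Delta\,d\theta$. Let $\rho\to0$. The two choices of $\Theta_\pm$ give $u^+-U_0\ge0$ and $u^+-U_0\le0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:current}]
Let $\Sigma$ be the set of points of $B$ near which $u$ is not almost everywhere constant. It is closed in $B$, and we must show that it is empty. By Lemmas~\ref{lem:flux} and \ref{lem:monotone}, $\Sigma$ is contained in the union of the resonances.

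Suppose $\Sigma\ne\emptyset$. By Baire's theorem there are an open set $B'$ meeting $\Sigma$ and a stratum $N\subset Z_{\bar k}$ with $\Sigma\cap B'\subset N$. We may take $B'$ to be a coordinate ball in which $N$ is a flat disc. If $N$ has codimension at least two, then $B'\setminus N$ is connected and $u$ is constant on $B'$, which is impossible. So $N$ is a hypersurface, and $u$ equals constants $u^\pm$ on its two sides. It remains to prove $u^+=u^-$.

Assume (H4a), so that $M=D\cL$. Pick $I_0\in\cQ\cap N\cap B'$. By (G3), $\cL(I_0,\cdot)$ has a nondegenerate maximum. For every small $w\in\R^n$ there is a point near it with $\partial_\phi\cL=(w,-\omega\cdot w)$. This point is a simple zero of $M$, and it has $\bj=w$. Concentrating $p_a$ there gives a flux vector as close to $w$ as we like. By Lemma~\ref{lem:monotone}, $u$ is constant near $I_0$, so $u^+=u^-$.

Assume (H4b). By analyticity, conditions (1) and (2) of Lemma~\ref{lem:crossing} hold on an open dense subset of $N$. By (G3), so does (4). Almost every point of $N$ lies on no other resonance. Pick $I_0\in N\cap B'$ with all these properties. If $k\cdot\gamma(I_0)\notin\Z$, apply Lemma~\ref{lem:crossing}. Otherwise Lemma~\ref{lem:flux}, with $c=\pm\nabla y(I_0)$, gives fluxes that cross $N$ transversally in both directions. Since $\nabla u=(u^+-u^-)\,\delta_0(y)\nabla y$, where $\delta_0$ is the Dirac mass, Lemma~\ref{lem:monotone} again gives $u^+=u^-$.
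\end{proof}

\section{Genericity}\label{sec:generic}

We now prove Proposition~\ref{prop:generic} by parametric transversality. The functions $K$, $\cL$ and $M$ are linear in the perturbation. We write $K_g$, $\cL_g$ and $M_g$ for the contribution of $g$.

\subsection{Varying the potential}

\begin{lemma}\label{lem:approx}
Fix $I$, an integer $r\ge1$ and $b\in C^\infty(\T^{n+1})$. There are $g\in\cP_\sigma$ for which $K_g(I,\cdot)$ and $\cL_g(I,\cdot)-b$ are arbitrarily small in $C^r$. For these, $M_g(I,\cdot)$ is arbitrarily close to $Db$ in $C^{r-1}$.
\end{lemma}

\begin{proof}
Let $q_0(t_0)$ be the value given by (H2). Take a smooth $a(q)\ge0$, supported in a small ball around it that avoids $q_*$, and normalized by $\int a(q_0(t))\,dt=1$. As the ball shrinks, the support of $a(q_0(t))$ shrinks to $t_0$. For the smooth potential $g=-a(q)\,b(\phi-t_0\xi-\beta(t_0))$ we have $K_g=0$ and
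\[
\cL_g(I,\phi)=\int a(q_0(t))\,b\bigl(\phi+(t-t_0)\xi+\beta(t)-\beta(t_0)\bigr)\,dt\ \longrightarrow\ b(\phi)\quad\text{in }C^r .
\]
Since $z_0\to z_*$ exponentially, the $C^r$ norms of $K_g(I,\cdot)$ and $\cL_g(I,\cdot)$ are at most $C\|g\|_{C^{r+1}}$. So we may replace $g$ by a trigonometric polynomial.
\end{proof}

\begin{lemma}\label{lem:sard}
Let $\mathcal N$ be a finite-dimensional second countable manifold. Let $g\mapsto\Psi_g\in C^\infty(\mathcal N,\R^r)$ be affine and continuous on $\cP_\sigma$. Suppose that $g\mapsto\Psi_g(w)$ is onto for every $w\in\mathcal N$. Then $0$ is a regular value of $\Psi_g$ for a residual set of $g$.
\end{lemma}

\begin{proof}
Let $\mathcal N'\subset\mathcal N$ be compact. The set of $g$ for which all zeros of $\Psi_g$ in $\mathcal N'$ are regular is open. By compactness, the linear part of $g\mapsto\Psi_g(w)$ is onto on one finite-dimensional subspace $\mathcal V$, for all $w$ near $\mathcal N'$. By Sard's theorem, for any $g_0$, almost every $g\in g_0+\mathcal V$ belongs to that open set. So it is dense. Now exhaust $\mathcal N$ by compact sets.
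\end{proof}

\subsection{Generic properties of the zeros}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
In each application of Lemma~\ref{lem:sard} below, the range is an affine subspace of $\R^r$. So it is enough to show that it is dense, and we do this with Lemma~\ref{lem:approx}.

For (G1), let $i\in\{n,n+1\}$. Let $\mathcal N$ consist of the $(I,\phi,t_2,\dots,t_i)$ for which $\phi,\phi+t_2\xi,\dots,\phi+t_i\xi$ are distinct points. Let $\Psi$ list the values of $M$, $DM$ and $D^2M$ at them. The values of $Db$, $D^2b$ and $D^3b$ at distinct points are arbitrary, so Lemma~\ref{lem:sard} applies. Generically, $\Psi^{-1}(0)$ is a manifold of dimension $(2n+i)-3i$. It is countable for $i=n$ and empty for $i=n+1$.

For (G2), let $\mathcal N$ consist of the $(I,\phi,c,(t_i),(t_i'))$ for which the $6n+6$ points are distinct. It has dimension $9n+7$. Let $\Psi$ list the values of $M$ at these points and the $3n+2$ differences of consecutive integrals. If $M$ is changed by $Db$, each integral changes by the difference of the values of $b$ at its endpoints. The values of $b$ and $Db$ at distinct points are arbitrary, so Lemma~\ref{lem:sard} applies. There are $9n+8$ equations, so generically there is no solution.

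For (G3), there are countably many $I$ and $\bar k$, and we may fix them. The Morse property follows from Lemma~\ref{lem:sard} with $\Psi=\partial_\phi\cL(I,\cdot)$. The condition on $K_{\bar k}$ is open. Adding $a_1\cos2\pi\bar k\cdot\phi+a_2\sin2\pi\bar k\cdot\phi$ to $g$ adds $a_1\cos2\pi\theta+a_2\sin2\pi\theta$ to $K_{\bar k}$. For almost every $(a_1,a_2)$ the result is a Morse function, by Sard's theorem. Its maximum value is a convex function of $(a_1,a_2)$, so it is differentiable almost everywhere, and at such parameters the maximum point is unique. The same applies to the minimum. So the condition is dense.
\end{proof}

\appendix

\section{Shadowing currents by random chains}\label{sec:shadowing}

We prove Proposition~\ref{prop:shadowing}. Errors in the central direction could grow exponentially over $1/\eps$ excursions, so we do not shadow a given pseudo-orbit. We choose each excursion at random according to the current position, and we bound the density of the resulting process by running it backward.

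Extend each $S_a$ to a diffeomorphism of $X$ that is $O(\eps)$-close to $S_0$ in $C^2$. We shall use the estimate
\begin{equation}\label{eq:iterates}
T^{\pm j}=T_0^{\pm j}+O(\eps j^5)\quad\text{in }C^2,\qquad 1\le j\le\eps^{-1/10}.
\end{equation}
It holds because $T_0^j$ has $C^3$ norm $O(j)$, and $T_0^{-j}T^j$ is the composition of the maps $T_0^{-i-1}TT_0^i=\id+O(\eps j^3)$, $0\le i<j$. The same argument applies to $T^{-1}$.

\begin{lemma}\label{lem:local}
There are $r,C>0$ and $\vartheta<1$ such that the following holds for $k\le\eps^{-1/10}$. Given $x_0$ and $|\sv_0|,|\su_k|\le r$, there is an orbit segment $(x_j,\su_j,\sv_j)_{j=0}^k$ of $F$ with these data and with $|\su_j|,|\sv_j|\le r$. As functions of the data, $x_k-T^kx_0$, $\su_0$ and $\sv_k$ have $C^1$ norm at most $C\vartheta^k$.
\end{lemma}

\begin{proof}
Give $I$ a large weight in the metric of $X$, so that $\operatorname{Lip}T<\kappa_0$ for some $\kappa_0>1$ with $\mu_0\kappa_0<1$. Write \eqref{eq:fenichel} as
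\[
x_{j+1}=T(x_j)+E_j,\qquad \sv_{j+1}=A^s_j\sv_j,\qquad \su_j=(A^u_j)^{-1}\su_{j+1}.
\]
For small $r$, the right-hand sides define a contraction of the space of sequences with $|\su_j|,|\sv_j|\le r$, for the distance $\max_j\kappa_0^{-j}|\cdot|$. So the solution exists and is $C^1$ in the data, with derivatives $O(\kappa_0^k)$.

Clearly $|\sv_j|\le r\mu_0^j$ and $|\su_j|\le r\mu_0^{k-j}$. Let a prime denote differentiation with respect to the data. Then $|\sv_{j+1}'|\le\mu_0|\sv_j'|+C\mu_0^j\kappa_0^k$, so $|\sv_j'|\le Ck\mu_0^j\kappa_0^k$. Likewise $|\su_j'|\le Ck\mu_0^{k-j}\kappa_0^k$. Since $E$ vanishes on $\{\su=0\}$ and on $\{\sv=0\}$, each $E_j$ has $C^1$ norm at most $Ck(\mu_0\kappa_0)^k$. Finally,
\[
x_k-T^kx_0=\sum_{j<k}\bigl[T^{k-j-1}(Tx_j+E_j)-T^{k-j-1}(Tx_j)\bigr].
\]
By \eqref{eq:iterates}, this has $C^1$ norm at most $Ck^3(\mu_0\kappa_0)^k$.
\end{proof}

Let $m=\lceil C_0\log\eps^{-1}\rceil$. For $S$ equal to $\id$, $T$ or one of the $S_a$, put $\cT_S=T^mST^m$. By \eqref{eq:iterates}, $\cT_S$ and its inverse are $\eps^{-1}$-Lipschitz.

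\begin{lemma}\label{lem:cross}
If $C_0$ is large, then for each $S$ there are maps $R_1,R_2,R_3$ of $(x,\sv,\bar\su)$, defined for $x\in X$ and $|\sv|,|\bar\su|\le r$, with $C^1$ norm at most $\eps^{10}$ and the following property. Suppose that
\begin{equation}\label{eq:cross}
\bar x=\cT_S(x)+R_1,\qquad \su=R_2,\qquad \bar\sv=R_3 .
\end{equation}
If $S=S_a$, suppose also that $x$ is within $\eps$ of $T^{-m}\cD_a$. Then $(\bar x,\bar\su,\bar\sv)$ is the image of $(x,\su,\sv)$ under $F^{2m}$, or under $F^{2m+1}$ if $S=T$.
\end{lemma}

\begin{proof}
For $S=\id$ and $S=T$ this is Lemma~\ref{lem:local}. For $S=S_a$, write $F^{2m}=F^kF^{2\ell}F^k$ with $k=m-\ell$. Denote the middle passage by $(x_1,\su_1,\sv_1)\mapsto(x_2,\su_2,\sv_2)$, and fix $\ell$ so large that $|\su_1|,|\sv_2|<r/2$ on the homoclinic orbit.

By Lemma~\ref{lem:scattering} and the implicit function theorem, $(x_2,\su_1,\sv_2)$ is a function of $(x_1,\sv_1,\su_2)$ for $|\sv_1|,|\su_2|\le\eps^3$, with $C^2$ norm $O(\eps^{-3})$. When $\sv_1=\su_2=0$ it gives $x_2=T^\ell S_aT^\ell x_1$. Take as unknowns the six quantities
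\[
x_1-T^kx,\quad \su,\quad \sv_1,\quad \bar x-T^kx_2,\quad \su_2,\quad \bar\sv .
\]
Lemma~\ref{lem:local}, applied to the two outer passages, expresses them as a function of themselves and of $(x,\sv,\bar\su)$. This function has $C^1$ norm at most $\vartheta^k\eps^{-O(1)}$, with an exponent independent of $C_0$. So it has a fixed point, which obeys a bound of the same form. By the $C^2$ bounds, so does $\bar x-\cT_S(x)$. Take $C_0$ large, and extend the three maps to all $x$ with a cutoff.
\end{proof}

The next lemma lets us make $\psi$ positive. It is the only place where the Diophantine estimate in (H3) is used.

\begin{lemma}\label{lem:background}
For each $B_i$ there is an $\eps^{-1}$-Lipschitz function $0\le\rho_i\le1$, equal to $1$ on $\overline{B_i}\times\T^n$ and supported in $2B_i\times\T^n$, with $\|\rho_i\circ T-\rho_i\|_1=O(\eps^{1+\beta_0})$ for some $\beta_0>0$.
\end{lemma}

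\begin{proof}
Let $0\le A(I)\le1$ be smooth, equal to $1$ near $\overline{B_i}$ and supported in $2B_i$. Put $j_0=\lfloor\eps^{-1/10}\rfloor$ and $\rho_i=j_0^{-1}\sum_{j<j_0}A\circ T^j$. By \eqref{eq:inner} and \eqref{eq:iterates},
\[
\rho_i\circ T-\rho_i=\frac\eps{j_0}\sum_{j<j_0}w\circ T_0^j+O(\eps^{3/2}),\qquad w=-\nabla A\cdot\partial_\varphi K_1 .
\]
The function $w$ is smooth and has mean zero in $\varphi$.

Consider the finite-dimensional space spanned by $1,\omega_1,\dots,\omega_n$, with any norm. By analyticity and compactness, every unit vector in it has, at every point of $\overline{2B_i}$, a derivative of bounded order that is bounded away from zero. The classical sublevel estimate (see \cite{Rus01}) then gives $\operatorname{meas}\{I\in2B_i:|v(I)|\le t\|v\|\}\le Ct^{\beta_1}$ for all $v\ne0$ in this space, with $\beta_1>0$. By (H3), $\|\bar k\cdot\xi\|\ge c|\bar k|^{-\tau_*}$.

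So for $k\ne0$, the set of $I\in2B_i$ where $\operatorname{dist}(k\cdot\omega,\Z)\le j_0^{-1/2}$ has measure at most $C|k|^Cj_0^{-\beta_1/2}$. Off this set, averaging multiplies the $k$-th Fourier coefficient of $w$ by at most $j_0^{-1/2}$. These coefficients decay faster than any power of $|k|$. By Parseval's identity, the $L^2$ norm of the average of $w$ is bounded by a negative power of $j_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shadowing}]
\textbf{Step 1: a network.} Take $L$ copies of $X$. With $\bc_i=(\psi,(\chi_a))$, define on the $i$-th copy
\[
\chi_{S_a}=\chi_a,\qquad \chi_T=\psi+C\rho_i,\qquad \chi_\id=C_1\rho_i-\chi_T-\sum_a\chi_a .
\]
These are nonnegative if the constant $C_1$ is large. For each $S$, introduce an edge $e$ from this copy to itself, with map $\cT_e=\cT_S$ and weight $w_e=\chi_S\circ T^m$. For $i<L$, add an edge from copy $i$ to copy $i+1$, with map $\cT_\id$ and weight $\eps\alpha_i$. The source is $w_{\rm so}=\eps\alpha_0$ on the first copy. The sink is $w_{\rm si}=\eps\alpha_L$ on the last. On each copy put
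\[
W_{\rm out}=w_{\rm si}+\sum_{e\text{ leaving}}w_e,\qquad W_{\rm in}=w_{\rm so}+\sum_{e\text{ entering}}w_e\circ\cT_e^{-1}.
\]

The action changes by $O(\eps m)$ under $T^{\pm m}$. So on copy $i$, the difference $W_{\rm out}-W_{\rm in}$ equals
\[
\bigl[\dv\bc_i-\eps(\alpha_{i-1}-\alpha_i)\bigr]\circ T^{-m}+C(\rho_i-\rho_i\circ T^{-1})\circ T^{-m}+C_1\bigl(\rho_i\circ T^m-\rho_i\circ T^{-m}\bigr)+O(\eps^2m).
\]
By Lemma~\ref{lem:background}, the sum over all copies of $\|W_{\rm out}-W_{\rm in}\|_1$ is at most $\eps/4$. Put
\[
W=\max(W_{\rm out},W_{\rm in})+\eps^2 .
\]
The weights and $W$ are bounded and $\eps^{-2}$-Lipschitz, and
\begin{equation}\label{eq:mass}
\int W\,d\nu\le C_2,\qquad \int(W-W_{\rm out})\,d\nu\le\eps/3 .
\end{equation}

\textbf{Step 2: chains.} Let $e_0\dots e_{k-1}$ be a word of consecutive edges. A \emph{chain} for it is a sequence $(\hat x_j,\su_j,\sv_j)_{j=0}^k$ with $\sv_0=0$ and $\su_k=0$, whose consecutive terms are related by \eqref{eq:cross} for $e_j$.

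The relation \eqref{eq:cross} carries a $1$-Lipschitz graph $\su\mapsto(x,\sv)$ to another one. Indeed, given $\bar\su$, the equation $\su=R_2$ on the graph is a contraction. Its solution is $O(\eps^{10})$-Lipschitz in $\bar\su$, so $(\bar x,\bar\sv)$ is $O(\eps^9)$-Lipschitz in $\bar\su$. Starting from the graph $\{x=x_0,\ \sv=0\}$, we see that there is a unique chain with $\hat x_0=x_0$, and that it is $C^1$ in $x_0$.

Let $x_j$ be the final $x$-coordinate of the chain for the prefix $e_0\dots e_{j-1}$ with the same $x_0$. The $j$-th points of the two chains lie on the same graph, and $|\su_j|\le\eps^{10}$. Hence
\[
|x_j-\hat x_j|\le\eps^{10}.
\]
The first equation in \eqref{eq:cross} can be solved for $x$. The same argument then runs backward with graphs over $\sv$, the Lipschitz constants being $O(\eps^8)$. So the chain is also uniquely determined by its endpoint $y=\hat x_k$, which is arbitrary. Let $y_j$ be the initial $x$-coordinate of the chain for the suffix $e_j\dots e_{k-1}$ with endpoint $y$. Then $|y_j-\hat x_j|\le\eps^{10}$. Consequently
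\begin{equation}\label{eq:close}
|x_j-y_j|\le2\eps^{10},\qquad |x_j-\cT_{e_j}^{-1}(y_{j+1})|=O(\eps^9).
\end{equation}
The point of these estimates is that $x_j$ depends only on $x_0$ and the earlier edges, while $y_j$ depends only on $y$ and the later ones.

Suppose that $w_{e_j}(x_j)>0$ for all $j<k$. By Lemma~\ref{lem:cross} the chain is then a true orbit, and so are the chains with nearby $x_0$. They begin on $\{\sv=0\}$ and end on $\{\su=0\}$. On these manifolds the symplectic form is the pullback by $x$. So the bijection $x_0\mapsto x_k$ preserves $\nu$ near such a point.

\textbf{Step 3: the random process.} Distribute $x_0$ according to the measure $w_{\rm so}\,d\nu$, whose mass is $\eps(1+O(\eps))$. At $x_j$, choose an outgoing edge $e$ with probability $w_e(x_j)/W(x_j)$, and move to the corresponding $x_{j+1}$. Stop with \emph{success} with probability $w_{\rm si}(x_j)/W(x_j)$. Stop with \emph{failure} with the remaining probability $1-W_{\rm out}(x_j)/W(x_j)$.

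By Step 2, the density of $x_k$ with respect to $\nu$ is
\[
f_k(y)=\sum_{e_0\dots e_{k-1}}w_{\rm so}(x_0)\prod_{j<k}\frac{w_{e_j}(x_j)}{W(x_j)}
=W(y)\sum_{e_0\dots e_{k-1}}\frac{w_{\rm so}(y_0)}{W(y_0)}\prod_{j<k}\frac{w_{e_j}(x_j)}{W(x_{j+1})}.
\]
Here, for each word, $x_0=y_0$ is determined by $x_k=y$. Using \eqref{eq:close}, the Lipschitz bounds and $W\ge\eps^2$, we get
\[
\frac{w_{e_j}(x_j)}{W(x_{j+1})}\le q_{e_j}(y_{j+1}),\qquad\text{where}\quad q_e=\frac{w_e\circ\cT_e^{-1}+\eps^3}{W}.
\]
For small $\eps$ we have $w_{\rm so}/W+\sum_{e\text{ entering}}q_e\le1$. So the $q_e$ are transition probabilities for a backward process $y=y_k,y_{k-1},\dots$, which we stop with probability $w_{\rm so}/W$ at each step. The quantity $f_k(y)/W(y)$ is at most the probability that this process stops in this way after exactly $k$ steps. Summing over $k$ gives
\[
\sum_{k\ge0}f_k\le W .
\]

By \eqref{eq:mass}, the total mass of failures is at most $\int(W-W_{\rm out})\,d\nu\le\eps/3$. The mass of the runs that last more than $3C_2/\eps$ steps is at most $\eps/3$, since $\sum_k\int f_k\,d\nu\le C_2$. The initial mass exceeds $2\eps/3$. Hence some run succeeds within $3C_2/\eps$ steps.

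Its chain is a true orbit that visits the copies in order. Each step takes time at most $2m+1$ and changes $I$ by $O(\eps m)$. On copy $i$, the action stays within $O(\eps m)$ of $2B_i$. Take for $t_i$ the midpoint of the step from copy $i$ to copy $i+1$, and for $t_L$ the final time.
\end{proof}

\end{document}
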